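\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\D}{{\bf D}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rank}{\mathrm{rank}}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title[The spectral measure of standard quotients]{The spectral measure of compact standard quotients of semisimple symmetric spaces}
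\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y=\Gamma\backslash G/H$ be any compact standard quotient of a non-Riemannian semisimple symmetric space. We prove that the joint spectral measure of the invariant differential operators on $L^2(Y)$ is a countable sum of absolutely continuous measures on real affine spaces of infinitesimal characters. In particular, the Laplacian has no singular continuous spectrum. It has a basis of eigenfunctions if and only if the underlying triple $(G,H,L)$ is of Type~I. For irreducible triples of Type~II we give a Plancherel formula for the tempered part of $L^2(Y)$, whose measure is the Plancherel measure of the non-compact space $G/H$. These results prove the conjectures of Mehdi and Olbrich on the spectral decomposition of standard quotients.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected semisimple Lie group with finite center, and $X=G/H$ is a symmetric space without Riemannian factors.

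\subsection{The question.}
Suppose that a connected reductively embedded subgroup $L\subset G$ acts properly and transitively on $X$. Following Mehdi and Olbrich \cite{MO}, we call $(G,H,L)$ a properly transitive triple. The group $Q:=L\cap H$ is compact. Every torsion free cocompact lattice $\Gamma\subset L$ gives a closed pseudo-Riemannian manifold $Y=\Gamma\backslash X$, called a standard quotient. Kobayashi conjectured that every space with a compact quotient has a standard one; see \cite{KT}, \cite{KMT} for recent progress.

One wants to decompose $L^2(Y)$ under the commutative algebra $\D(X)$ of invariant differential operators. This algebra contains the Laplacian $\Delta_Y$ of the Killing form, but no elliptic operator. So the compactness of $Y$ says nothing about the type of the spectrum. The starting point is the $\D(X)$-equivariant decomposition
\begin{equation}\label{dec}
L^2(Y)\cong\widehat{\bigoplus_{\pi\in\widehat L}}\,N_\Gamma(\pi)\otimes V_\pi^Q
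\end{equation}
with finite dimensional multiplicity spaces $N_\Gamma(\pi)$, see \cite[Section 7]{MO}.

The triple is of Type~I if, after enlarging $L$ by compact factors, a minimal parabolic $P_L\subset L$ is transitive on $X$. Then $\D(X)$ acts on each $V_\pi^Q$ by a character, and the spectrum is discrete (\cite{MO}, \cite{KK25}). All other triples are of Type~II. In the numbering of \cite[Thm.~2.12]{MO}, the irreducible ones are
\begin{enumerate}
\item[8.] $(SO_e(3,4),\,SO(2)\times SO_e(1,4),\,G_{2(2)})$,
\item[9.] $(SO_e(4,4),\,SO(3)\times SO_e(1,4),\,Spin(3,4))$,
\item[10.] $(SO(8,\C),\,SO_e(1,7),\,Spin(7,\C))$,
\item[12.] $(G_1\times G_1,\,\Delta G_1,\,L_1\times H_1)$, where $(G_1,H_1,L_1)$ is a properly transitive triple with $G_1$ simple.
\end{enumerate}
There are also many reducible ones. For Type~II, a spectral decomposition was obtained in \cite{MO} only for certain reducible triples, where the problem is one about tensor products. For no irreducible triple of Type~II was it decided whether the spectrum is discrete.

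Mehdi and Olbrich make three predictions. The first is a direct integral decomposition of $V_\pi^Q$, and hence of $L^2(Y)$, over representations of $G$ (Conjectures 1.1 and 11.16 in \cite{MO}). The second is that the measure is a countable sum of absolutely continuous measures on affine spaces (end of Section 11). The third is that the spectrum is never discrete for Type~II (Section 9). We prove all three.

\subsection{Strategy and main results.}
We parametrize characters of $\D(X)$ by infinitesimal characters $\lambda\in\fe_\C$, where $\fe$ is the real span of the roots of $\fg_\C$.

\begin{itemize}
\item[({\bf A})] {\em For every properly transitive triple and every $\pi\in\widehat L$, the spectral measure of $\D(X)$ on $V_\pi^Q$ is a countable sum of measures, each absolutely continuous on a real affine space $\lambda_0+iV$. Here $V\subset\fe$ and $0\le\dim V\le\rank_\R X$. The same holds for $L^2(Y)$.} (Thm.~\ref{main})
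\item[({\bf B})] {\em The Laplacian of a compact standard quotient has no singular continuous spectrum.} (Cor.~\ref{nosc})
\item[({\bf C})] {\em Conjectures 1.1 and 11.16 of \cite{MO} are true.} (Cor.~\ref{conj})
\end{itemize}
No temperedness is assumed in (A), and $\lambda_0$ need not be the parameter of a unitary representation of $G$. The idea of the proof is as follows. The moments of the spectral measure of a suitable vector are integrals over $L$ of a matrix coefficient of $L^2(X)$ against one of $\pi$. Inserting the Plancherel formula of $X$ makes these integrals diverge. We damp them with a complex parameter and continue back to zero, crossing poles along affine hyperplanes. This gives a sum of contour integrals over affine spaces. Positivity of the spectral measure then forces each contour to be an affine space of Hermitian characters.

For irreducible triples of Type~II and tempered $\pi$, no damping is needed.
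\begin{itemize}
\item[({\bf D})] {\em Let $(G,H,L)$ be irreducible of Type~II, and let $\pi\in\widehat L$ be tempered. Then
$$V_\pi^Q\cong\int^\oplus_{\widehat G_H}\mathcal N(\rho,\pi)\otimes\mathcal M_\rho\,d\mu_X(\rho).$$
Here $\mu_X$ and $\mathcal M_\rho$ are the Plancherel measure and the multiplicity spaces of $L^2(X)$. The space $\mathcal N(\rho,\pi)\subset\Hom_L(W_{\rho,\infty},V_{\pi,\infty})$ has a scalar product given by an absolutely convergent integral. The most continuous spectrum of $Y$ has dimension $\rank_\R X$, and the absolutely continuous spectrum of $\Delta_Y$ contains a half-line with infinite multiplicity.} (Thm.~\ref{planch}, Cor.~\ref{half})
\item[({\bf E})] {\em For an arbitrary triple and any $\Gamma$, the space $L^2(Y)$ has an orthonormal basis of eigenfunctions of $\Delta_Y$ if and only if the triple is of Type~I.} (Thm.~\ref{dich})
\end{itemize}
For Triples 8--10 it follows that all $L^2$-eigenfunctions come from non-tempered representations of $L$.

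We state the limits of these results. We do not list the affine spaces that occur for a given non-tempered $\pi$. In (C) we use duals of eigenspace representations, which the conjectures allow but which may be reducible; irreducible unitary representations suffice in the situation of (D). The formula proposed in \cite{MO} for the dimension of the most continuous spectrum is verified here only for irreducible triples.

\subsection{Relations to earlier work.}
The spectral theory of $Y$ was begun by Kassel and Kobayashi. They constructed eigenfunctions by Poincar\'e series \cite{KK16} and treated the case of Type~I \cite{KK25}. For some triples of Type~II, Mehdi and Olbrich constructed continuous families of eigendistributions, using Frahm's work \cite{Fr}. They left open whether these families contribute to $L^2(Y)$.

Our tools have classical models. The existence of a spectral decomposition, which is a preliminary step here, comes from Nelson's analytic vectors \cite{Ne}. Section~\ref{secreg} uses the idea of Bernstein's functional equation \cite{Be}. Combining residues with positivity is the method of Langlands \cite{La}, see also \cite{HO}. The Hermitian form in (D) is the period of Ichino and Ikeda \cite{II}, and its use follows the strongly tempered case in Sakellaridis--Venkatesh \cite{SV}. Lemma~\ref{herz} is a variant of the criterion of Benoist and Kobayashi \cite{BK}. The Plancherel theorem for $X$ (\cite{De}, \cite{BS}) is an essential input.

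\subsection{Structure of the paper.}
Section~\ref{secvec} introduces the vectors whose spectral measures we compute. Section~\ref{secres} is Euclidean and can be read on its own. Section~\ref{secreg} regularizes integrals over $L$. We prove (A)--(C) in Section~\ref{secmain}, (D) in Section~\ref{sectemp}, and (E) in Section~\ref{secdich}.

\section*{Notational conventions}

Let $\sigma$ be the involution defining $X$, with $-1$-eigenspace $\fq$. We fix a Cartan involution $\theta$ that commutes with $\sigma$ and preserves $L$. Write $\fg=\fk\oplus\fs$, $K_L=K\cap L$ and $o=eH$. Then $Q\subset K_L$ and $Ko=K_Lo$. The center of $L$ is compact. Haar measure on $L$ is normalized to push forward to the invariant measure on $X$. The left regular representation on $X$ is denoted by $\ell$. For a representation $(\rho,W_\rho)$, we write $\tilde\rho$ for the dual and $W_{\rho,\pm\infty}$ for the smooth and distribution vectors.

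We take the following from \cite[Section 11.1]{MO}. There are norms $\|g\|$ and $\|x\|$ on $G$ and $X$. The spaces $\mathcal S(G)$ and $\mathcal S(X)$ consist of the functions whose derivatives decay faster than every power of the norm, and $\mathcal S(X)\cong\mathcal S(L)^Q$. The map $\ell:\mathcal Z(\fg)\to\D(X)$ is onto.

Choose maximal abelian subspaces $\fa_L\subset\fl\cap\fs$ and $\fa\subset\fs$ with $\fa_L\subset\fa$, and a Cartan subalgebra $\ft\oplus\fa$ of $\fg$. The space $\fe:=i\ft^*\oplus\fa^*$ is Euclidean for the Killing form. Real parts and complex conjugates in $\fe_\C$ refer to $\fe$. We identify $\mathcal Z(\fg)$ with $\C[\fe_\C]^W$, where $W$ is the complex Weyl group. The Casimir element becomes $\langle\lambda,\lambda\rangle$ plus a constant. Put
$$\lambda^*:=\theta\bar\lambda,\qquad m^*(\lambda):=\overline{m(\lambda^*)},\qquad\Sigma:=\{\lambda\in\fe_\C\mid\lambda^*\in W\lambda\}.$$
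Then $m\mapsto m^*$ is the formal adjoint, and $\Sigma$ is a finite union of real subspaces. We regard spectral measures as $W$-invariant measures on $\Sigma$. Fix generators $p_i=p_i^*$ of $\C[\fe_\C]^W$, and let $N$ be their largest degree.

\section{Generalities I: Vectors coming from the symmetric space}\label{secvec}

Let $\pi$ be a unitary representation of $L$ on a separable Hilbert space. For $u\in(V_{\pi,\infty})^Q$ and $D\in\D(X)$, the vector $Du$ is the value at $o$ of $D$ applied to the function $lo\mapsto\pi(l)u$. For $f\in L^1(X)$ we define
$$T_f:=\int_Lf(lo)\,\pi(l)^{-1}\,dl\ :\ V_\pi\longrightarrow V_\pi^Q.$$
Then $\|T_f\|\le\|f\|_1$. If $f\in\mathcal S(X)$, then $T_fv$ is a smooth vector and $DT_fv=T_{Df}v$. A change of variables gives, for $f,f'\in\mathcal S(X)$,
\begin{equation}\label{unfold}
\langle T_fv,T_{f'}v'\rangle=\int_L\langle\ell(l)f,f'\rangle\,\langle\pi(l)v,v'\rangle\,dl.
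\end{equation}

Let $\Delta=\Omega_G-2\Omega_K$ be the sum of the squares of an orthonormal basis of $\fg$ for the form $-\langle\cdot,\theta\,\cdot\rangle$. We need a theorem of Langlands on elliptic semigroups, together with its kernel bounds.

\begin{fact}[\cite{Ro}, Chapters I and III]\label{heat}
Let $M>0$ be even. There are functions $\phi_t\in\mathcal S(G)$, $t>0$, with the following property. In every continuous Banach representation of $G$, the operators $S_t$ given by $\phi_t$ form the continuous semigroup generated by the closure of $-\Delta^M$. For $U\in\mathcal U(\fg)$ of degree at most $2M$ and $0<t\le1$ one has $\|US_t\|\le C_U/t$.
\end{fact}

We always take $2M>N$. A \emph{basic vector} is a vector $T_fv$, where $v$ is $K_L$-finite and $f=S_tf_0$, with $0<t\le1$ and $f_0\in C_c^\infty(X)$ of a single $K$-type. Note that $f\in\mathcal S(X)$. Letting $t\to0$, we see that for each $M$ the basic vectors span a dense subspace of $V_\pi^Q$.

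\begin{pro}\label{esa}
Every formally self-adjoint $D\in\D(X)$ is essentially self-adjoint on $(V_{\pi,\infty})^Q$, and $\D(X)$ has a unique spectral decomposition on $V_\pi^Q$. The spectral measure $\mu_u$ of a basic vector $u$ satisfies
\begin{equation}\label{tail}
\int_\Sigma\exp\Big(\varepsilon\sum_i|p_i|\Big)\,d|\mu_u|<\infty\quad\mbox{for some }\varepsilon>0.
\end{equation}
\end{pro}

\begin{proof}
Represent $D$ by an element of $\mathcal Z(\fg)$ of degree at most $2M$. We apply Fact~\ref{heat} to $L^1(X)$. Since $D$ commutes with $S_t$,
$$\|D^nS_tf_0\|_1=\|(DS_{t/n})^nf_0\|_1\le(Cn/t)^n\|f_0\|_1.$$
So basic vectors are analytic for $D$, and $D$ is essentially self-adjoint by \cite{Ne}. Applying this to $\sum p_i^2$ gives existence and uniqueness of the spectral decomposition \cite[Cor.~5.10]{MO}. Analyticity for each $p_i$ gives (\ref{tail}).
\end{proof}

We will use the following remark. Suppose that an operator is essentially self-adjoint on a closed subspace and is extended by an essentially self-adjoint operator on the whole space. Then the two resolvents agree on the subspace, and so do the spectral measures.

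\section{Generalities II: Residual functionals}\label{secres}

A \emph{flat} is a set $\Pi=\lambda_0+V_\C$, where $V\subset\fe$ is a real subspace. Its dimension is $\dim V$. Its \emph{contours} are the sets $\lambda_1+iV\subset\Pi$, equipped with Euclidean measure. The contour whose real part is orthogonal to $V$ is the \emph{axis} $\Pi_0$. Passing to the axis commutes with $W$ and with $*$.

A \emph{linear factor} is a function $\langle\lambda,\omega\rangle+c$ with $\omega\in\fe$ and $c\in\C$. A meromorphic function $\Phi$ on $\Pi$ is \emph{admissible} if for every $R$ there is a product $q$ of linear factors, not identically zero on $\Pi$, with the following property. On the tube $|\Re\lambda|<R$, the function $q\Phi$ is holomorphic and $O(e^{-C|\lambda|^N})$ for every $C$.

A \emph{residual functional of dimension at most $d$} is a finite sum of functionals
\begin{equation}\label{resid}
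\C[\fe_\C]\ni m\longmapsto\int_{\mathcal C}(\partial m)\,\Phi\,d\lambda.
\end{equation}
Here $\partial$ is a differential operator with constant coefficients, $\Phi$ is admissible on a flat of dimension at most $d$, and $\mathcal C$ is a contour of that flat avoiding the poles. After integrating by parts, we may assume that $\partial$ only involves directions orthogonal to the flat.

\emph{Changing the contour in (\ref{resid}) alters the functional by a residual functional of smaller dimension.} Indeed, join the two real parts by a generic path. It crosses the real parts of the polar hyperplanes one at a time. At each crossing we apply Cauchy's theorem in one variable.

\begin{lem}\label{mom}
Let $\nu$ be a complex measure on $\Sigma$ satisfying (\ref{tail}). If $\int m\,d\nu=0$ for all polynomials $m$, then $\nu=0$.
\end{lem}

\begin{proof}
The map $(p_i)$ sends $\Sigma$ properly into a real vector space, and its fibres are the $W$-orbits. For each polynomial $m$, the push-forward of $m\nu$ has an exponential tail and vanishing moments. Hence it is zero. Now disintegrate $\nu$ over the orbits. Polynomials separate the points of each orbit, so almost all fibre measures vanish.
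\end{proof}

\begin{pro}\label{pos}
Let $\mu$ be a positive $W$-invariant measure on $\Sigma$ satisfying (\ref{tail}). Assume that $m\mapsto\int m\,d\mu$ is a residual functional of dimension at most $d$. Then $\mu$ is a finite sum of measures $\Phi\,d\lambda$. Each of them lives on the axis $\Pi_0\subset\Sigma$ of a flat of dimension at most $d$, and its density $\Phi$ is real analytic.
\end{pro}

\begin{proof}
We use induction on $d$, where dimension $-1$ means the zero functional. Collect the terms on each flat $\Pi$ of dimension $d$ on a single contour $\mathcal C_\Pi$. This gives
\begin{equation}\label{rep}
\int m\,d\mu=\sum_\Pi\sum_\beta\int_{\mathcal C_\Pi}(\partial^\beta m)\,\Phi_{\Pi,\beta}\,d\lambda+\mathcal R'(m).
\end{equation}
Here $\mathcal R'$ has dimension less than $d$. The $\partial^\beta$ are derivatives in affine coordinates $g_1,g_2,\dots$ that vanish on $\Pi$ and are constant along it. Write $\Phi_\Pi:=\Phi_{\Pi,0}$, and put $\Phi_\Pi=0$ for flats that do not occur. Fix a tube containing all contours and axes involved.

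Given $\Pi$, let $b$ be a polynomial that is not identically zero on $\Pi$. We require it to vanish to high order on all other flats in (\ref{rep}), and on the poles of the $\Phi_{\Pi,\beta}$ in the tube. Such a $b$ exists, because none of these flats contains $\Pi$. If we replace $m$ by $bm$, then only the terms on $\Pi$ remain, and we may move the contour to $\Pi_0$.

{\it Claim 1: $\Phi_{\Pi,\beta}=0$ for $\beta\ne0$.}

For large $k$, all moments of $g_i^kb\mu$ vanish. By Lemma~\ref{mom} this measure is zero, so $g_ib\mu=0$. Suppose that $\beta\neq0$ has maximal length among the indices with $\Phi_{\Pi,\beta}\ne0$. Inserting $g^\beta bm$ into (\ref{rep}) gives $\int_{\Pi_0}bm\,\Phi_{\Pi,\beta}\,d\lambda=0$ for all $m$. Since $b\Phi_{\Pi,\beta}$ decays exponentially, it vanishes. This contradiction proves the claim.

We now have
\begin{equation}\label{top}
\int bm\,d\mu=\int_{\Pi_0}bm\,\Phi_\Pi\,d\lambda\quad\mbox{for all }m.
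\end{equation}
Thus $\Phi_\Pi$ is determined by $\mu$, and the family $(\Phi_\Pi)$ is $W$-equivariant.

{\it Claim 2: If $\Phi_\Pi\ne0$, then $\Pi_0\subset\Sigma$.}

Let $\mathcal O$ be the orbit of $\Pi$ under the group generated by $W$ and $*$. Let $\mathcal C$ be the union of the axes of the members of $\mathcal O$, and let $\Phi$ be the function on $\mathcal C$ given almost everywhere by the $\Phi_{\Pi'}$. Choose a polynomial that is not identically zero on any member of $\mathcal O$, and vanishes to high order on all other flats and on the poles. Let $B$ be the product of its images under the group. Then $B$ is $W$-invariant and $B=B^*$. For $W$-invariant $m$ we have $m^*=\bar m$ on $\Sigma$. Therefore
\begin{equation}\label{posit}
\int_{\mathcal C}m(\lambda)\,\overline{m(\lambda^*)}\,B^2\Phi\,d\lambda=\int B^2|m|^2\,d\mu\ \ge\ 0.
\end{equation}

Polynomials are dense in $L^2(\mathcal C)$ for the sum of $|B^2\Phi|\,d\lambda$ and its image under $*$. Indeed, on each axis this measure has an exponential tail. Moreover, for each axis there is a polynomial that is non-zero almost everywhere on it and vanishes on the others. After averaging over $W$, the left side of (\ref{posit}) is thus non-negative for all $W$-invariant $m\in C_c(\mathcal C)$.

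Suppose that $\Pi_0\not\subset\Sigma$. Then there is a point $\lambda\in\Pi_0\setminus\Sigma$ that lies on no other member of $\mathcal O$ and satisfies $B^2\Phi(\lambda)\neq0$. The orbits $W\lambda$ and $W\lambda^*$ are disjoint. Let $m_1\ge0$ be a $W$-invariant bump function concentrated near $W\lambda$, and put $m_2:=m_1\circ *$. For $m=m_1+\zeta m_2$, the left side of (\ref{posit}) equals
$$\bar\zeta\int_{\mathcal C}m_1^2B^2\Phi\,d\lambda+\zeta\int_{\mathcal C}m_2^2B^2\Phi\,d\lambda.$$
This is non-negative for all $\zeta\in\C$, so both integrals vanish. But the first is non-zero if the support of $m_1$ is small. The claim follows.

Let $\Phi_\Pi\ne0$. By Claim 2, (\ref{top}) and Lemma~\ref{mom}, we have $b\mu=b\,\Phi_\Pi\,d\lambda$ as measures on $\Sigma$. Hence $0\le\Phi_\Pi\,d\lambda\le\mu$. A polar hyperplane that meets $\Pi_0$ does so in real codimension one, and $\Phi_\Pi$ would not be integrable there. So $\Phi_\Pi$ has no poles on $\Pi_0$.

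Distinct axes of dimension $d$ meet in null sets. Thus $\mu-\sum_\Pi\Phi_\Pi\,d\lambda$ is a positive $W$-invariant measure. Moving each $\mathcal C_\Pi$ to $\Pi_0$ in (\ref{rep}) shows that its moments form a residual functional of dimension less than $d$. We conclude by induction.
\end{proof}

Residual functionals will arise by analytic continuation. An \emph{admissible family} on $\Pi=\lambda_0+V_\C$ is a meromorphic function $\Phi(z,\lambda)$ on $\{\Re z>-1\}\times\Pi$ that satisfies the admissibility condition locally uniformly in $z$. We now allow factors $\langle\lambda,\omega\rangle+az+c$ with $a\in\R$.

Let $z_0\ge0$. A contour $\mathcal C$ is \emph{regular at $z_0$} if none of the factors with $\omega\not\perp V$ vanishes on $\{z_0\}\times\mathcal C$. It is then regular at nearby points as well. For $y\in\fe$ we obtain a meromorphic germ at $z_0$,
\begin{equation}\label{germ}
I(z)=\int_{\mathcal C}(\partial m)(\lambda+zy)\,\Phi(z,\lambda)\,d\lambda.
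\end{equation}

\begin{lem}\label{cont}
The germ $I$ continues meromorphically along $[0,z_0]$. As functions of $m$, its Laurent coefficients at $z=0$ are residual functionals of dimension at most $\dim\Pi$.
\end{lem}

\begin{proof}
We use induction on $\dim\Pi$. Two contours that are regular at the same point give germs that differ by finitely many residues. Each residue is an integral over a hyperplane of $\Pi$ of the form $\Pi'+zy'$, with $y'\in V$. After a translation it is again a germ of the form (\ref{germ}), on the flat $\Pi'$.

Cover $[0,z_0]$ by finitely many intervals, on each of which one contour is regular. Changing contours on the overlaps continues $I$ to $0$, up to germs to which the induction hypothesis applies. At $z=0$ we expand the integrand of (\ref{germ}) in powers of $z$. The coefficients have the form (\ref{resid}).
\end{proof}

\section{Regularized integrals over $L$}\label{secreg}

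Let $\pi\in\widehat L$, and let $c$ be a matrix coefficient of $\pi$ between $K_L$-finite vectors. We want to integrate $c$ against functions on $G$ that grow.

The roots of $\fg$ restrict to weights of a finite dimensional representation of $\fl$. So we can subdivide the closed Weyl chamber $\fa_L^+$ into finitely many simplicial cones $\sum_j\R_+\omega_j$ with two properties. Each cone lies in a closed Weyl chamber of $(\fg,\fa)$, and all roots of $\fg$ are integral on the $\omega_j$. On a cone we write $a_t=\exp\sum t_j\omega_j$ and $|t|=\sum t_j$. Let $J(t)$ be the Jacobian of polar coordinates on $L$. For $F\in C^\infty(G)$ we put
$$\Lambda_z(F):=\sum_{\rm cones}\int_{K_L}\int_{K_L}\int_{t\ge0}(Fc)(k_1a_tk_2)\,J(t)\,e^{-z|t|}\,dt\,dk_1\,dk_2.$$
Thus $\Lambda_0(F)=\int_LFc\,dl$ whenever this integral converges absolutely.

An \emph{elementary weight} is a function
$$\phi(t)=e^{s\cdot t}\,t^k\,\psi(e^{-t_1},e^{-t_2},\dots),$$
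where $s$ is a complex vector, $k$ is a multi-index, and $\psi$ is smooth on the closed unit cube.

The function $c(a_t)J(t)$ is a finite sum of elementary weights. To see this, use the coordinates $x_\alpha=e^{-\alpha}\in[0,1]$ on $\fa_L^+$, where $\alpha$ runs through the simple roots of $\fl$. Near each point of the closed cube, $c$ is a finite sum of terms $x^s(\log x)^k$ times an analytic function. This is the expansion along the walls due to Harish-Chandra and Casselman--Mili\v ci\'c (\cite{CM}, \cite[Ch.~VIII]{Kn}). Now use a partition of unity, and note that the $x_\alpha$ are monomials in the $e^{-t_j}$.

Let $\mathcal F_r$ be the Fr\'echet space of smooth functions on $G$ all of whose two-sided derivatives are $O(\|g\|^r)$. The algebra $\mathcal Z(\fg)$ acts on it by right derivatives. For large $\Re z$, the functional $\Lambda_z$ is continuous on $\mathcal F_r$.

\begin{pro}\label{bfun}
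For every $r\geq0$ there is a $W$-invariant polynomial $b_z(\lambda)$, which is a product of factors $\langle\lambda,\omega\rangle-z+c'$ with $\omega\in\fe$ and $c'\in\C$, with the following property. The family $F\mapsto\Lambda_z(b_zF)$ extends to a holomorphic family of continuous functionals on $\mathcal F_r$ for $\Re z>-1$.
\end{pro}

\begin{proof}
The function $c(k_1ak_2)$ is a finite sum of products of continuous functions of $k_1,k_2$ with matrix coefficients evaluated at $a$. Translations by $K_L$ commute with $\mathcal Z(\fg)$ and act equicontinuously on $\mathcal F_r$. So it is enough to treat \emph{elementary functionals}
\begin{equation}\label{elem}
F\longmapsto p(z)\int_{\R_+^{\mathcal J}}F'(a_t)\,\phi(t)\,e^{-z|t|}\,dt.
\end{equation}
Here $\mathcal J$ is a subset of the generators of one cone, $p$ is a polynomial, $F'$ is a fixed two-sided derivative of $F$, and $\phi$ is an elementary weight with exponent $s$.

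Choose $C$ with $\|a_t\|\le e^{C|t|}$. Call (\ref{elem}) \emph{good} if $\Re s_j\le-Cr-1$ for all $j\in\mathcal J$. A good functional is holomorphic for $\Re z>-1$. Applying a polynomial $b_z$ to $F$ turns it into a finite sum of good functionals. Hence the proposition follows from the next claim by induction, taking the product of all polynomials used.

{\it Claim: Let $j\in\mathcal J$. There is a $b_z$ of the required form such that (\ref{elem}), evaluated at $b_zF$, is a finite sum of elementary functionals in $F$. In each of them, either $j$ is removed from $\mathcal J$ or $s_j$ is replaced by $s_j-1$. The other $s_i$ are unchanged.}

Let $\fm\subset\fg$ be the centralizer of $\omega_j$. Let $\bar\fn$ be the sum of the root spaces on which $\omega_j$ is negative. For $b\in\mathcal Z(\fg)$ we have
$$b=\gamma(b)+\sum_iY_iU_i,$$
with $\gamma(b)\in\mathcal Z(\fm)$, root vectors $Y_i\in\bar\fn$, and $U_i\in\mathcal U(\fg)$. Under the Harish-Chandra isomorphisms, $\gamma$ is the inclusion of invariant polynomials followed by a translation. The element $\omega_j\in\mathcal Z(\fm)$ corresponds to the function $\lambda(\omega_j)$. Put
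$$q(x):=(x+s_j-z)^{k_j+1},\qquad b_z(\lambda):=\prod_{w\in W}q\big((w\lambda)(\omega_j)+c_j\big).$$
We choose the constant $c_j$ so that it cancels the translation in the factor $w=1$. Then $\gamma(b_z)=q(\omega_j)\,U_z$, where $U_z\in\mathcal Z(\fm)$ depends polynomially on $z$.

The right derivative by $\omega_j$ is $\partial/\partial t_j$. Integrating by parts, we move $q(\omega_j)$ onto $\phi e^{-z|t|}$. The boundary terms at $t_j=0$ are elementary functionals without the index $j$. The transposed operator $(s_j-z-\partial/\partial t_j)^{k_j+1}$ annihilates $e^{(s_j-z)t_j}t_j^{k_j}$. So each remaining term contains a derivative of $\psi$ with respect to $t_j$, and hence a factor $e^{-t_j}$.

It remains to treat the terms $Y_iU_i$. Let $Y$ be a root vector for $-\alpha$, where $\alpha(\omega_j)>0$. At $a_t$, the right derivative by $Y$ equals the left derivative times $\pm e^{-\alpha(\log a_t)}$. The cone lies in one Weyl chamber of $\fg$. Therefore $e^{-\alpha(\log a_t)}$ is a monomial in the $e^{-t_i}$ that is divisible by $e^{-t_j}$. This proves the claim.
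\end{proof}

\section{The spectral measure}\label{secmain}

We use the Plancherel theorem of Delorme \cite{De} and van den Ban--Schlichtkrull \cite{BS} in the following form.

\begin{fact}\label{inv}
Let $f_0\in C_c^\infty(X)$ be $K$-finite. There are finitely many flats $\Pi_j$ of dimension at most $\rank_\R X$, contours $\mathcal C_j\subset\Pi_j$, and meromorphic families $\Pi_j\ni\lambda\mapsto f_{j,\lambda}\in C^\infty(X)$ without poles on $\mathcal C_j$, such that the following holds.
\begin{enumerate}
\item[(i)] The function $f_{j,\lambda}$ has infinitesimal character $\lambda$.
\item[(ii)] For each tube there are $r>0$ and a product $q$ of linear factors such that $q(\lambda)f_{j,\lambda}$ is holomorphic on the tube and satisfies
$$|q(\lambda)\,\ell(U)f_{j,\lambda}(x)|\le C_U(1+|\lambda|)^{n_U}\|x\|^r,\qquad U\in\mathcal U(\fg).$$
\item[(iii)] Let $m$ be a $W$-invariant continuous function that decreases rapidly on the $\mathcal C_j$. The corresponding spectral multiplier on $L^2(X)$ sends $f_0$ to $\sum_j\int_{\mathcal C_j}m(\lambda)f_{j,\lambda}\,d\lambda$.
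\end{enumerate}
\end{fact}

The $f_{j,\lambda}$ are the normalized Eisenstein integrals applied to the Fourier transforms of $f_0$, split according to infinitesimal character. Part (ii) is the estimate for normalized Eisenstein integrals on vertical strips in \cite[Part I]{BS}.

\begin{thm}\label{main}
Let $(G,H,L)$ be a properly transitive triple, and let $\pi\in\widehat L$. The spectral measure of every basic vector in $V_\pi^Q$ is a finite sum of measures with real analytic densities on axes $\Pi_0\subset\Sigma$ of dimension at most $\rank_\R X$. Consequently, the spectral measures of $\D(X)$ on $V_\pi^Q$ and on $L^2(Y)$ are equivalent to countable sums of such measures.
\end{thm}

\begin{proof}
Let $u=T_fv$ with $f=S_tf_0$, and put $c(l):=\langle\pi(l)v,v\rangle$. For $m\in\C[\fe_\C]^W$ set $F_m(g):=\langle\ell(g)mf,f\rangle$. By (\ref{unfold}),
\begin{equation}\label{m1}
\int m\,d\mu_u=\Lambda_0(F_m).
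\end{equation}
The restriction of $F_m$ to $L$ is a convolution of two elements of $\mathcal S(L)$. Hence $\Lambda_z(F_m)$ is an entire function of $z$.

On the $K$-type of $f_0$, the operator $\Delta^M$ acts as the central element $P(\lambda)=(\langle\lambda,\lambda\rangle+c_0)^M$, for some real $c_0$. So $f$ arises from $f_0$ by the multiplier $e^{-tP}$. On tubes, $\Re P$ grows like $|\lambda|^{2M}$, and $2M>N$. Put
$$F_{j,\lambda}(g):=e^{-tP(\lambda)}\,\langle\ell(g)f_{j,\lambda},f\rangle.$$
Fix a tube and use Fact~\ref{inv}(ii) together with $f\in\mathcal S(X)$. For some $r$, the family $q(\lambda)F_{j,\lambda}$ is holomorphic with values in $\mathcal F_r$. Each of its seminorms is $O(e^{-C|\lambda|^N})$ for every $C$. Fact~\ref{inv}(iii) and Fubini's theorem give, for large $\Re z$,
\begin{equation}\label{m2}
\Lambda_z(F_m)=\sum_j\int_{\mathcal C_j}m(\lambda)\,\Lambda_z(F_{j,\lambda})\,d\lambda.
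\end{equation}

The function $F_{j,\lambda}$ has infinitesimal character $\lambda$. Therefore
$$\Lambda_z(F_{j,\lambda})=b_z(\lambda)^{-1}\Lambda_z(b_zF_{j,\lambda}).$$
By Proposition~\ref{bfun}, applied on each tube, this is an admissible family on $\Pi_j$. For large $z_0$ we may shift $\mathcal C_j$ slightly so that it is regular at $z_0$. Now apply Lemma~\ref{cont} to the right side of (\ref{m2}) and take the constant Laurent coefficient at $z=0$. We obtain a residual functional $\mathcal R$ of dimension at most $\rank_\R X$. By (\ref{m1}) it satisfies $\mathcal R(m)=\int m\,d\mu_u$ for all invariant $m$.

Since $\mu_u$ is $W$-invariant, the average of $\mathcal R$ over $W$ computes all moments of $\mu_u$. The first assertion now follows from Propositions~\ref{esa} and \ref{pos}.

Countably many basic vectors span a dense subspace of $V_\pi^Q$, and only countably many $\pi$ occur in (\ref{dec}). This gives the second assertion.
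\end{proof}

\begin{cor}\label{nosc}
The Laplacian $\Delta_Y$ has no singular continuous spectrum. Its absolutely continuous subspace is the orthogonal complement of the joint $L^2$-eigenfunctions of $\D(X)$.
\end{cor}

\begin{proof}
On an axis $\lambda_0+iV$ with $V\ne0$, the Casimir is a polynomial in $y\in V$ with quadratic part $-|y|^2$. It therefore pushes absolutely continuous measures forward to absolutely continuous measures. The axes with $V=0$ carry the joint eigenfunctions.
\end{proof}

We turn to the representation theoretic form of the decomposition. Let $\Xi$ be the space of $*$-characters of $\D(X)$. Let $\widehat G_H$ be the set of irreducible unitary representations of $G$ with a non-zero $H$-fixed distribution vector. In \cite[Prop.~11.4]{MO} a natural map
$$E:\Hom_L(W_{\rho,\infty},V_{\pi,\infty})\otimes(W_{\rho,-\infty})^H\longrightarrow(V_{\pi,-\infty})^Q$$
is constructed. It is characterized by
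\begin{equation}\label{Emap}
\pi(\varphi)E(\Phi\otimes\eta)=\Phi(\rho(\varphi)\eta),\qquad\varphi\in C_c^\infty(X).
\end{equation}

\begin{cor}[Conjectures 1.1 and 11.16 of \cite{MO}]\label{conj}
There is a topological space $\widehat G_H^L\supset\widehat G_H$ of classes of $H$-cospherical representations of finite length with infinitesimal character, with a continuous finite-to-one map to $\Xi$, such that the following holds. For every $\pi\in\widehat L$, the maps $E$ induce a unitary equivalence
$$V_\pi^Q\cong\int^\oplus_{\widehat G_H^L}\big[\Hom_L(W_{\rho,\infty},V_{\pi,\infty})\otimes(W_{\rho,-\infty})^H\big]_0\,d\mu_\pi(\rho),$$
where $[\,\cdot\,]_0$ denotes a measurable family of Hilbert subspaces. Likewise, matrix coefficients induce
$$L^2(Y)\cong\int^\oplus_{\widehat G_H^L}\big[(W_{\tilde\rho,-\infty})^\Gamma\otimes(W_{\rho,-\infty})^H\big]_0\,d\mu_\Gamma(\rho).$$
The measures have the form described in Theorem~\ref{main}.
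\end{cor}

\begin{proof}
For $\chi\in\Xi$ with non-zero eigenspace on $X$, let $\rho_\chi$ be the dual of the eigenspace representation of \cite[Prop.~11.1]{MO}. It is cospherical and of finite length, and the delta distribution $\delta_o$ is an $H$-fixed distribution vector. Let $\widehat G_H^L$ be the union of $\widehat G_H$ and the set of all $\rho_\chi$. Give it the coarsest topology in which the map to $\Xi$ is continuous and the second set is open and closed.

By Proposition~\ref{esa} and the theorem of Gelfand--Kostyuchenko \cite[Remark 5.3]{MO}, the space $V_\pi^Q$ is a direct integral over $\Xi$. Its fibres are Hilbert spaces contained in the $\chi$-eigenspaces of $(V_{\pi,-\infty})^Q$. For $\rho=\rho_\chi$, the map $\Phi\mapsto E(\Phi\otimes\delta_o)$ is a bijection onto this eigenspace; see the proof of \cite[Prop.~11.4(i)]{MO}. We transport the fibres along these bijections, and the measure along $\chi\mapsto\rho_\chi$. The statement for $L^2(Y)$ follows by summing over (\ref{dec}), as explained in \cite[Section 11.3]{MO}.
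\end{proof}

\section{The tempered spectrum of irreducible triples of Type II}\label{sectemp}

Let $\varrho_G$, $\varrho_H$, $\varrho_L$ be the half sums of positive restricted roots. Let $\kappa:G\to\fa^+$ be the Cartan projection, and let $N_G$ be the Iwasawa unipotent subgroup. For dominant $\eta\in\fa^*$, let $\varphi_\eta$ be the positive spherical function of $G$. It satisfies
\begin{equation}\label{HC}
\varphi_\eta(e^a)\le C(1+|a|)^d\,e^{(\eta-\varrho_G)(a)},\qquad a\in\fa^+.
\end{equation}
We write $\varphi^L_0$ for the analogous function of $L$ with parameter $0$. Let $e_K$ be the projection onto the $K$-invariant vectors.

\begin{lem}\label{herz}
If $\int_He^{-(\varrho_G+\eta)(\kappa(h))}\,dh<\infty$, then on $L^2(X)$ we have
$$\|e_K\ell(g)e_K\|^2\le\varphi_\eta(g)\,\varphi_\eta(g^{-1}).$$
\end{lem}

\begin{proof}
Put $A=e_K\ell(g)e_K$. Then $A^*A=\ell(\beta)$ for a bi-$K$-invariant probability measure $\beta$. The integral $M_0:=\int\varphi_\eta\,d\beta$ equals the right side of the asserted inequality.

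Let $0\le\psi\in C_c(K\backslash G/K)$, and put $f(xH):=\int_H\psi(xh)\,dh$. With $\Psi_n:=\check\psi*\beta^{*n}*\psi$ we have
$$\langle(A^*A)^nf,f\rangle=\int_H\Psi_n(h)\,dh.$$
Choose $\psi'\in C_c(K\backslash G/K)$ with $\psi'\ge0$ and $\psi(x)\le\psi'(xy)$ for all $x$ and all $y$ in a fixed neighborhood of $e$. Then $\Psi_n(x)\le\Psi'_n(xy)$ for $\Psi_n':=\check\psi*\beta^{*n}*\psi'$. Integration over $y$ in a neighborhood of $e$ in $\exp(\fa)N_G$ gives
$$\Psi_n(e^a)\,e^{(\varrho_G+\eta)(a)}\le C\int_\fa\int_{N_G}\Psi'_n(e^{a'}n')\,e^{(\varrho_G+\eta)(a')}\,dn'\,da'=C\int_G\Psi'_n\,\varphi_\eta=C'M_0^n.$$
Hence $\langle(A^*A)^nf,f\rangle\le C''M_0^n$. The operator $A^*A$ preserves positivity, and every $K$-invariant function in $C_c(X)$ is dominated by some such $f$. So the spectral measures of a dense set of vectors are supported in $[0,M_0]$.
\end{proof}

For the rest of this section the triple is irreducible of Type~II.

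\begin{lem}\label{conv}
There is an $\eta$ such that $\Theta:=\varphi_\eta$ satisfies
$$\|e_K\ell(g)e_K\|\le\Theta(g)\qquad\mbox{and}\qquad\int_L\Theta\,\varphi_0^L\,dl<\infty.$$
\end{lem}

\begin{proof}
In Cases 9, 10 and 12 we have $2\varrho_H=\varrho_G\circ\kappa$ on the positive chamber of $H$. For group manifolds this is clear. In Cases 9 and 10, both sides equal $3t$ and $6t$, respectively, on the ray $(t,0,0,0)$. In these cases we take $\eta=\varepsilon\varrho_G$.

In Case 8 we have $\varrho_G=(\frac52,\frac32,\frac12)$, and $2\varrho_H=3t$ on the ray $(t,0,0)$. Here we take $\eta=(\frac12+\varepsilon,0,0)$.

In every case Lemma~\ref{herz} applies, and $\varphi_\eta(g^{-1})=\varphi_\eta(g)$. This gives the first inequality.

By (\ref{HC}), the second assertion holds if
$$\varrho_G(\kappa(e^a))-\varrho_L(a)>\eta(\kappa(e^a))\qquad\mbox{for }0\ne a\in\fa_L^+.$$
The left side is one quarter of the sum of the absolute values of the eigenvalues of $\mathrm{ad}(a)$ on $\fg/\fl$. It is positive, because $\fl$ contains no non-zero ideal of $\fg$. For small $\varepsilon$ this settles Cases 9, 10 and 12.

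In Case 8, $\fg/\fl$ is the seven-dimensional representation of $G_2$. We have $\kappa(e^a)=(a_1,a_2,a_3)$ with $a_1=a_2+a_3$. The left side is $\frac12(a_1+a_2+a_3)=a_1$, which exceeds $(\frac12+\varepsilon)a_1$.
\end{proof}

We write the abstract Plancherel formula of $X$ as
$$L^2(X)\cong\int^\oplus_{\widehat G_H}W_{\tilde\rho}\otimes\mathcal M_\rho\,d\mu_X(\rho),\qquad f\mapsto\hat f.$$
Here $\mathcal M_\rho\subset(W_{\rho,-\infty})^H$ is a finite dimensional Hilbert space. Let $w\mapsto\bar w$ be the conjugate linear isomorphism $W_\rho\to W_{\tilde\rho}$. For $f\in C_c^\infty(X)$ and an orthonormal basis $(\eta_j)$ of $\mathcal M_\rho$, we have
\begin{equation}\label{four}
\hat f(\rho)=\sum_j\overline{\rho(\bar f)\eta_j}\otimes\eta_j.
\end{equation}

Let $f\in L^2(X)$ have $K$-type $\tau$, of dimension $d_\tau$. Then the function $\sup_k|f(kx)|$ has $L^2$-norm at most $d_\tau\|f\|_2$. So Lemma~\ref{conv} gives
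\begin{equation}\label{chh}
|\langle\ell(g)f,f'\rangle|\le d_\tau d_{\tau'}\,\Theta(g)\,\|f\|_2\|f'\|_2.
\end{equation}
This is a bound on an operator norm, so it also holds in $W_{\tilde\rho}$ for $\mu_X$-almost every $\rho$. A tempered unitary representation $\pi$ of $L$ satisfies the same bound with $\varphi^L_0$ in place of $\Theta$ \cite{CHH}. Summing over $K$-types and $K_L$-types, we find that
\begin{equation}\label{alpha}
\alpha_{\rho,\pi}(w\otimes v,w'\otimes v'):=\int_L\langle\tilde\rho(l)w,w'\rangle\,\langle\pi(l)v,v'\rangle\,dl
\end{equation}
converges absolutely on smooth vectors and is continuous in each of them.

\begin{thm}\label{planch}
Let $(G,H,L)$ be irreducible of Type~II, and let $\pi$ be a tempered unitary representation of $L$. For $\mu_X$-almost every $\rho$, the form $\alpha_{\rho,\pi}$ is positive semidefinite. Let $\mathcal N(\rho,\pi)$ be the associated Hilbert space. The map $T_fv\mapsto\hat f\otimes v$ extends to a spectral decomposition
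$$V_\pi^Q\cong\int^\oplus_{\widehat G_H}\mathcal N(\rho,\pi)\otimes\mathcal M_\rho\,d\mu_X(\rho).$$
If $\pi$ is irreducible, then $\mathcal N(\rho,\pi)$ embeds into $\Hom_L(W_{\rho,\infty},V_{\pi,\infty})$, and the decomposition is induced by the maps $E$.
\end{thm}

\begin{proof}
Let $f,f'\in\mathcal S(X)$ be $K$-finite, and let $v,v'$ be $K_L$-finite. Insert the Plancherel formula into (\ref{unfold}). The bounds above justify Fubini's theorem, and we get
\begin{equation}\label{iso}
\langle T_fv,T_{f'}v'\rangle=\int\alpha_{\rho,\pi}\big(\hat f(\rho)\otimes v,\hat f'(\rho)\otimes v'\big)\,d\mu_X(\rho).
\end{equation}
Here $\alpha_{\rho,\pi}$ is tensored with the scalar product of $\mathcal M_\rho$. In particular $\|T_fv\|\le C\|f\|_2$, where $C$ depends only on $v$ and on the $K$-types of $f$. Thus $T_fv$ and (\ref{iso}) extend to all $K$-finite $f\in L^2(X)$.

We may now multiply $\hat f$ by any bounded Borel function of $\rho$. Applying this to a countable dense family of finite sums $\sum f_i\otimes v_i$ shows that $\alpha_{\rho,\pi}\ge0$ almost everywhere. So (\ref{iso}) defines an isometry into the direct integral. Its image is stable under multiplication by bounded Borel functions, and it contains sections that span a dense subspace of almost every fibre. Hence the isometry is onto.

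Let $D\in\D(X)$ be formally self-adjoint. For large $M$, the basic vectors and their images under powers of $D$ span a core for $D$. On this core $D$ acts as multiplication by its eigenvalue on $\rho$. Both operators are self-adjoint after closure, so they coincide.

Now let $\pi$ be irreducible. For $n\in\mathcal N(\rho,\pi)$ define $\Phi_n$ by
$$\langle\Phi_nw,v\rangle:=\alpha_{\rho,\pi}(n,\bar w\otimes v).$$
This is a continuous $L$-map $W_{\rho,\infty}\to V_{\pi,-\infty}$. It takes values in $V_{\pi,\infty}$ by Claim 1 in the proof of \cite[Lemma 11.13]{MO}. The map $n\mapsto\Phi_n$ is injective. For $f\in C_c^\infty(X)$ we have $T_f^*=\pi(\bar f)$. So (\ref{Emap}) and (\ref{four}) give
$$\langle E(\Phi_n\otimes\eta),T_fv\rangle=\langle\Phi_n(\rho(\bar f)\eta),v\rangle=\langle n\otimes\eta,\hat f(\rho)\otimes v\rangle.$$
This says that the decomposition is induced by $E$.
\end{proof}

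Let $P_{\sigma\theta}\subset G$ be a minimal $\sigma\theta$-stable parabolic, with split component $\exp\fa_\fq$. For $\xi\in i\fa_\fq^*$, let $I^\xi$ be the representation induced from the character $e^\xi$ of $P_{\sigma\theta}$. These representations belong to the most continuous part of $L^2(X)$. Thus $\mu_X$ dominates Lebesgue measure on this family \cite{BS}.

\begin{pro}\label{nonzero}
Let $\pi$ be a $K_L$-spherical unitary principal series representation. Then $\alpha_{\rho,\pi}\ne0$ for every $\rho=I^\xi$. Moreover, $P_L\cap gP_{\sigma\theta}g^{-1}$ is compact for almost every $g\in G$.
\end{pro}

\begin{proof}
Put $Z:=G/P_{\sigma\theta}\times L/P_L$. The representation $\tilde\rho\otimes\pi$ acts on $L^2(Z)$ by $h\mapsto j(l,y)\,h(l^{-1}y)$, where $j$ is a continuous, nowhere vanishing cocycle. The bound (\ref{chh}) for the spherical vector extends to all $I^\xi$ by continuity. Hence
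$$\int_L\int_Z|j(l,y)|\,dy\,dl=\int_L\langle I^0(l)1,1\rangle\,\varphi^L_0(l)\,dl<\infty.$$
So $j(\cdot,y)\in L^1(L)$ for almost every $y$. For $s$ in the stabilizer $L_y$ we have $j(sl,y)=j(s,y)j(l,y)$. Integrating along cosets shows that $L_y$ carries a finite relatively invariant measure. Thus $L_y$ is compact, which proves the second assertion.

The character $j(\cdot,y)$ of $L_y$ is a product of complex powers of positive characters, so it is trivial on this compact group. Therefore $j(l,y)\,dl$ descends to a non-zero finite measure on $L_y\backslash L$. Let $\nu_y$ be its image under the injective map $l\mapsto l^{-1}y$. Then $\nu_y$ is a non-zero measure on $Z$. For continuous $h,h'$ we have
$$\alpha_{\rho,\pi}(h,h')=\int_Z\nu_y(h)\,\overline{h'(y)}\,dy.$$
If $\alpha_{\rho,\pi}$ vanished on smooth vectors, it would vanish on $C(Z)$ by uniform approximation. Then $\nu_y=0$ for almost every $y$, a contradiction.
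\end{proof}

By \cite{DKV}, infinitely many $K_L$-spherical unitary principal series representations occur in $L^2(\Gamma\backslash L)$. Let $\varrho_\fq$ be the half sum of the roots of $\fa_\fq$ in $P_{\sigma\theta}$. The Casimir acts on $I^\xi$ by $-|\xi|^2-|\varrho_\fq|^2$. We obtain the following.

\begin{cor}\label{half}
Let $Y$ come from an irreducible triple of Type~II. Then the whole family $(I^\xi)$ occurs in $L^2(Y)$ with Lebesgue measure and infinite multiplicity. In particular, the most continuous spectrum has dimension $\rank_\R X$. The absolutely continuous spectrum of $\Delta_Y$ contains $(-\infty,-|\varrho_\fq|^2]$ with infinite multiplicity.
\end{cor}

The dimension proposed at the end of \cite[Section 11]{MO} is $\rank_\R X$ minus the minimal dimension of the projection of $P_{\sigma\theta}\cap g^{-1}P_Lg$ to $\exp\fa_\fq$. By Proposition~\ref{nonzero} it agrees with Corollary~\ref{half}.

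\begin{cor}\label{noatom}
Let $\pi$ be tempered and $v\in V_\pi^{K_L}$. Then the spectral measure of $v$ for $\Omega_G$ has no atoms. For Triples 8--10 this holds for all $v\in V_\pi^Q$.
\end{cor}

\begin{proof}
On each series of positive dimension in the Plancherel formula of $X$, the Casimir is a non-constant polynomial. So by Theorem~\ref{planch}, an atom must come from a discrete series representation of $X$. For Triples 8--10 there is none, because $\rank\,K/(K\cap H)=1<\rank\,X$ \cite{OM}.

In Case 12, let $f_n$ be $K$-invariant probability densities whose supports shrink to $Ko=K_Lo$. Then $T_{f_n}v\to v$. Thus only representations with a $K$-fixed vector contribute to $v$. No discrete series representation of a non-compact simple group has such a vector.
\end{proof}

\section{A spectral characterization of Type I}\label{secdich}

\begin{thm}\label{dich}
Let $(G,H,L)$ be any properly transitive triple, and let $\Gamma\subset L$ be a torsion free cocompact lattice. The following assertions are equivalent:
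\begin{itemize}
\item[(i)] The triple is of Type~I.
\item[(ii)] $L^2(Y)$ has an orthonormal basis of joint eigenfunctions of $\D(X)$.
\item[(iii)] $L^2(Y)$ has an orthonormal basis of eigenfunctions of $\Delta_Y$.
\item[(iv)] $\Delta_Y$ has no absolutely continuous spectrum.
\end{itemize}
\end{thm}

\begin{proof}
Corollary~\ref{nosc} shows that (ii), (iii) and (iv) are equivalent. The implication (i)$\Rightarrow$(ii) is \cite[Thm.~7.3]{MO}.

Assume (ii). By \cite{DKV}, some $K_L$-spherical unitary principal series representation $\pi$ occurs in $L^2(\Gamma\backslash L)$. Let $v$ be its spherical unit vector. For every formally self-adjoint element of $\D(X)$, the spectral measure of $v$ is then purely atomic.

By the remark after Proposition~\ref{esa}, these measures do not change when we pass to a finite cover of the triple. So we may assume that $G=\prod G_i$ and $H=\prod H_i$, where each $X_i=G_i/H_i$ is irreducible. Let $\Omega_i$ be the Casimir of $G_i$. Let $L_i$ be the identity component of
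$$\{l\in L\mid lo\in X_i\}=L\cap\Big(G_i\times\prod_{j\ne i}H_j\Big).$$
This group is $\theta$-stable, and it acts properly and transitively on $X_i$. The kernel of its projection to $G_i$ lies in $Q$. With the image $\bar L_i$ of this projection, $(G_i,H_i,\bar L_i)$ is an irreducible properly transitive triple.

The vectors of $V_\pi$ fixed by the kernel form a tempered representation of $\bar L_i$. The operator $\Omega_i$ differentiates only along $X_i$. So its action on $(V_{\pi,\infty})^Q$ is the restriction of the action attached to this representation and to the triple $(G_i,H_i,\bar L_i)$. By the same remark, the two actions give $v$ the same spectral measure.

{\it Claim 1: Each $(G_i,H_i,\bar L_i)$ is of Type~I.}

Otherwise, Corollary~\ref{noatom} would show that the spectral measure of $v$ for $\Omega_i$ has no atoms.

By Claim 1 and the classification in \cite[Thm.~2.12]{MO}, the algebra $\fl_i$ has exactly one non-compact simple ideal $\fr_i$. Let $R_i$ be the corresponding subgroup. It is transitive on $X_i$ by \cite[Cor.~2.5]{MO}.

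{\it Claim 2: $\fr_i$ is an ideal of $\fl$.}

Suppose not. Then $\fr_i$ acts non-trivially, and hence faithfully, on $\fl/\fr_i$. The eigenvalue count in the proof of Lemma~\ref{conv} gives $\varrho_L>\varrho_{R_i}$ on non-zero hyperbolic elements of $\fr_i$. So the restriction of $\varphi_0^L$ to $R_i$ is square integrable. The same then holds for the positive definite function $\langle\pi(\cdot)v,v\rangle$.

By Godement's theorem \cite[13.8.6]{Di}, the representation of $R_i$ generated by $v$ is contained in $L^2(R_i)$. Since $v$ is spherical, its spectral measure for the Casimir $\Omega_{R_i}$ has no atoms.

On the other hand, the formulas of \cite[Section 3]{MO} for irreducible triples of Type~I show that $\Omega_i$ acts as a non-zero multiple of $\Omega_{R_i}$ on smooth vectors fixed by $K\cap L_i$. The operator $\Omega_{R_i}$ is essentially self-adjoint on this space \cite[Prop.~5.12]{MO}. Thus the spectral measure of $v$ for $\Omega_i$ has no atoms. This contradiction proves the claim.

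For $i\neq j$ we have $\fl_i\cap\fl_j\subset\fl\cap\fh$, which is compact. So the simple ideals $\fr_i$ of $\fl$ are distinct, and they commute. The projection of $\fr_i$ to $\fg_j$ therefore lies in $\fh_j$ and centralizes a group that is transitive on $X_j$. It acts trivially on $X_j$, so it is zero. Hence $\fr_i\subset\fg_i$.

It follows that $\fl=\bigoplus\fr_i+(\fl\cap\fh)$, so the $\fr_i$ are all the non-compact simple ideals of $\fl$. Up to compact factors of $L$, the triple is thus a product of triples of Type~I. It is therefore of Type~I.
\end{proof}

\end{document}
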